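# Instability of vortex columns under arbitrarily weak stratification

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lamb–Oseen vortex is spectrally stable in a homogeneous ideal fluid. In a stratified fluid a vortex can radiate internal waves, but under weak stratification these waves meet an absorbing critical layer. We prove that this layer never restores stability. Every smooth vortex column with rapidly decaying vorticity, nonzero circulation and decreasing angular velocity is linearly and nonlinearly unstable for the Boussinesq equations at **every** buoyancy frequency $N>0$. The proof combines an inner-outer gluing for a singular system of mixed type with a degree argument, which detects resonances between radiating waves and Kelvin waves.

## 1. Introduction

### 1.1. Physical background

Vortex columns are the simplest models for the coherent vortices of the atmosphere and the ocean. In a homogeneous fluid they are robust, and their oscillations, the Kelvin waves, are neutral. Gallay and Smets [5, 6] proved that the linearized Euler operator has purely imaginary spectrum for a class of columns containing the Lamb–Oseen vortex. Albritton and Ożański [1] proved instability for columns carrying a suitable axial flow.

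A stable stratification with buoyancy frequency $N$ lets the vortex emit internal gravity waves. Radiation can destabilize a vortex, as Broadbent and Moore [3] found for sound waves and Ford [4] for shallow water. By a formal WKBJ analysis, Le Dizès and Billant [8] predicted that the Lamb–Oseen vortex is unstable for large $N$. Their *ring modes* are trapped in an annulus and over-reflected at the corotation radius.

The picture changes when $N$ is smaller than the maximal angular velocity. A critical layer then appears where the Doppler-shifted frequency equals $-N$, and it absorbs waves. The computations of Riedinger, Le Dizès and Meunier [15] show that this layer stabilizes the radiative modes as $N$ decreases. They also show some bands of instability, caused by resonance with Kelvin waves. This leaves the following question.

*Is a vortex column that is stable at $N=0$ still stable when $N>0$ is small?*

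We answer it in the negative, and show that no positive value of $N$ is stable. To our knowledge, the published results on this problem are formal or numerical. For recent rigorous work on related questions, see [12] on columns driven by the Coriolis force, [2] on plane internal waves, and [9] on unstable manifolds for the stratified Euler equations.

Our starting point is the construction of Mack modes in supersonic boundary layers by Masmoudi, Wang, Wu and Zhang [11]. They trap a short wave in the hyperbolic zone of a mixed type equation, glue it to a solution across a critical layer, and obtain the imaginary part of the dispersion relation from the logarithmic singularity of that layer. We use this idea, but none of their results.

### 1.2. Problem and main results

We consider the Boussinesq equations, with $\nu\ge0$ and a fixed Prandtl number $\mathrm{Pr}>0$:

$$
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+be_z,\qquad
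\partial_tb+u\cdot\nabla b+N^2u_z=\frac{\nu}{\mathrm{Pr}}\Delta b,\qquad \operatorname{div}u=0. \tag{1.1}
$$

A vortex column is a field $U=r\Omega(r)e_\theta$. Its vorticity is $Z=2\Omega+r\Omega'$, and its Rayleigh discriminant is $\Phi=2\Omega Z$. The pair $(U^\nu,0)$ with $U^\nu=e^{\nu t\Delta}U$ solves (1.1), and it is steady for $\nu=0$. Our structure assumptions are

$$
\begin{aligned}
&Z(|x|)\ \text{is a Schwartz function on }\mathbb R^2,\qquad \int_0^\infty rZ\,dr=1,\\
&\Omega'\le0,\qquad \Omega'(r)<0\ \text{ whenever }\Omega(r)<\Omega(0).
\end{aligned} \tag{1.2}
$$

The value of the integral only fixes the unit of length. Since $\Omega'=r^{-3}\int_0^rs^2Z'\,ds$, the second line holds for every nonincreasing $Z$.

For $\nu=0$ we look for perturbations proportional to $e^{i(\theta+kz-\sigma t)}$. With $\omega=\sigma-\Omega(r)$, the linearized system is

$$
\begin{aligned}
&-i\omega u_r-2\Omega u_\theta=-p',\qquad -i\omega u_\theta+Zu_r=-ip/r,\qquad -i\omega u_z=-ikp+b,\\
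&-i\omega b+N^2u_z=0,\qquad (ru_r)'+iu_\theta+ikru_z=0.
\end{aligned} \tag{1.3}
$$

We call $(k,\sigma)$ an *unstable mode* if $k>0$, $\operatorname{Im}\sigma>0$, and (1.3) has a nonzero solution that is bounded, has $p=O(r)$ at the axis, and decays exponentially at infinity.

The ratio $\Phi/\Omega^2$ equals $4$ at $r=0$ and tends to $0$ at infinity. Set

$$
r_*=\max\{r:\Phi(r)=\Omega(r)^2\},\qquad N_*=\Omega(r_*).
$$

Then $0<N_*<\Omega(0)$, because $\Phi=4\Omega^2$ on any interval where $\Omega$ is constant.

**Theorem 1.1 (Linear instability).** *Assume (1.2) and let $N>0$. There is $M>3$ such that, for every sufficiently small $\varepsilon>0$, there is an unstable mode with*

$$
\varepsilon^{-M}\le k\le3\varepsilon^{-M},\qquad \varepsilon^2\le\operatorname{Re}\sigma\le4\varepsilon^2 .
$$

1. *If $N<N_*$, there is $\delta_\varepsilon>0$ such that every number in $(0,\delta_\varepsilon)$ is the growth rate $\operatorname{Im}\sigma$ of such a mode.*
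2. *If $N\ge N_*$, one can take $\operatorname{Im}\sigma=(\log2+o(1))/(4k\tau)$, with $\tau$ given by (3.5).*

**Theorem 1.2 (Nonlinear instability).** *Assume (1.2), let $N>0$, and let $k$ be the wave number of an unstable mode. Consider (1.1) on $\mathbb R^2\times(\mathbb R/\frac{2\pi}k\mathbb Z)$, and fix an integer $m\ge3$ and $\varkappa>0$. There are $c_0,C>0$ such that, for all small $\delta>0$ and all $0\le\nu\le\delta^\varkappa$, there is a solution with $(u-U^\nu,b)\in C([0,T_\delta];H^m)$ and*

$$
\|(u-U,b)(0)\|_{H^m}\le C\delta,\qquad T_\delta\le C|\log\delta|,\qquad \|u_{\ne}(T_\delta)\|_{L^2}\ge c_0 .
$$

*Here $u_{\ne}$ denotes $u$ minus its vertical mean.*

The solution thus moves a fixed distance away from all columnar flows. The main example is the following.

**Theorem 1.3 (Lamb–Oseen vortex).** *Let $U^\nu=r^{-1}\big(1-e^{-r^2/(1+4\nu t)}\big)e_\theta$. For every $N>0$ the inviscid vortex has infinitely many unstable modes. Moreover, there is a vertical period with the following property. For all integers $n\ge1$, $m\ge3$ and all small $\nu>0$, some perturbation of size at most $\nu^n$ in $H^m$ grows, in a time $O(|\log\nu|)$, to an $L^2$ size independent of $\nu$.*

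**Remark 1.4.** By [5], the Lamb–Oseen vortex has no growing mode in a homogeneous fluid, so $N=0$ is its only stable value. For this vortex $\Omega(0)=1$ and $N_*\approx0.387$.

**Remark 1.5.** The central case is $N<N_*$, where the critical layer borders the ring. Its mechanism is the resonance observed numerically in [15]. The modes for $N\ge N_*$ are the ring modes predicted in [8], and we follow them into the range $N_*\le N<\Omega(0)$, where a critical layer is already present. We give no lower bound for $\delta_\varepsilon$. The vertical period in Theorems 1.2 and 1.3 is chosen by the construction.

### 1.3. Notations

Constants $c,C>0$ may depend on $Z$ and $N$, but not on $\varepsilon$ or on the matching parameter $T\ge1$ used below. We write $A\sim B$ if $cB\le A\le CB$. We write $A\prec B$ if $|A|\le\varepsilon^{-C}B$ for small $\varepsilon$, with $C$ independent of $M$. Finitely many bounds $A\prec k^{-a}$ with $a>0$ occur, and we fix $M$ so large that they all imply $A\to0$. The symbol $o(1)$ refers to $\varepsilon\to0$ with $T$ fixed, uniformly in the other parameters. Finally, $O(\varepsilon^\infty)$ means $O(\varepsilon^n)$ for every $n$.

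## 2. Main ideas and sketch of proof

### 2.1. The radial system

Put $u_r=i\psi/r$ and $u_\theta=\varphi/r$. The second, third and fourth equations of (1.3) give

$$
p=\omega\varphi-Z\psi,\qquad u_z=\frac{k\omega p}{\omega^2-N^2},\qquad b=\frac{-ikN^2p}{\omega^2-N^2}. \tag{2.1}
$$

The other two are then equivalent to

$$
\psi'=-\frac\varphi r+h\omega p,\qquad \varphi'=\Big(\frac{Z'}\omega-\frac1r\Big)\psi+hZp,\qquad h=\frac{k^2r}{N^2-\omega^2}. \tag{2.2}
$$

For the unknown $X=(y,\eta)=(p/\omega,-\psi/k)$ this becomes

$$
y'=\beta y+kP\eta,\qquad \eta'=-\beta\eta-kQy+\frac y{kr}, \tag{2.3}
$$

where

$$
\beta=\frac Z{r\omega},\qquad P=\frac1r\Big(1-\frac\Phi{\omega^2}\Big),\qquad Q=\frac{r\omega^2}{N^2-\omega^2},\qquad \mu^2:=PQ=\frac{\omega^2-\Phi}{N^2-\omega^2}.
$$

We work in the parameter set

$$
\mathbb H=\{(k,\sigma):\ \varepsilon^{-M}\le k\le3\varepsilon^{-M},\ \ \varepsilon^2\le\operatorname{Re}\sigma\le4\varepsilon^2,\ \ 0\le\operatorname{Im}\sigma\le1/k\}.
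$$

We shall construct a solution $X^0$ that is regular at the axis, and a solution $X^\infty$ that decays exponentially when $\operatorname{Im}\sigma>0$. Since (2.3) is trace free,

$$
D(k,\sigma)=y^0\eta^\infty-\eta^0y^\infty
$$

does not depend on $r$. By (2.1), every zero of $D$ with $\operatorname{Im}\sigma>0$ is an unstable mode.

### 2.2. Mixed type and singularities

For real $\sigma$, the system oscillates where $\mu^2>0$ and is evanescent where $\mu^2<0$. Three places matter.

**The corotation radius $r_c$, where $\omega=0$.** Here $r_c\sim1/\varepsilon$, so the vorticity near $r_c$ is $O(\varepsilon^\infty)$. As $k$ is only a power of $1/\varepsilon$, the pole $Z'/\omega$ is negligible, and $\mu^2$ has in effect a double zero. Waves propagate to infinity for $r>r_c$. They also propagate in a *ring* $r_0<r<r_c$.

**The inner edge $r_0$ of the ring.** There are two cases.

- *Case A: $N<N_*$.* Then $r_0$ is the critical layer $\omega=-N$, a pole of $\mu^2$.
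- *Case B: $N\ge N_*$.* Then $r_0$ is a turning point, $\omega^2=\Phi$. The critical layer, if there is one, lies behind an evanescent zone.

**The core.** If $N<\Omega(0)$, then $\mu^2>0$ near the axis, because $\Phi(0)=4\Omega(0)^2$. This zone carries the Kelvin waves.

### 2.3. Inner-outer gluing and the dispersion relation

Where $P$ and $Q$ are nearly positive, we take principal roots and set

$$
E=(Q/P)^{1/4},\qquad \kappa=k\mu,\qquad w_\pm=Ey\mp i\eta/E,\qquad \rho=w_-/w_+ .
$$

Then (2.3) reads

$$
w_\pm'=\pm i\kappa w_\pm+\gamma w_\mp+(Fw)_\pm,\qquad \gamma=\frac{E'}E+\beta,\qquad (Fw)_\pm=\mp\frac{i(w_++w_-)}{2krE^2}. \tag{2.4}
$$

The outer approximation keeps only the first term. The inner approximations are $Y''+x^nY=0$, with $n=2$ at $r_c$, $n=1$ at a turning point, and $n=-1$ at the critical layer.

Gluing at $r_c$ gives $|\rho^\infty|\approx1/\sqrt2$ in the ring for real $\sigma$. In Case B the inner edge reflects totally. The dispersion relation is then approximately $e^{2ikS(\sigma)}=\sqrt2$, where $S$ is the integral of $\mu$ over the ring, and its roots are unstable.

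In Case A the critical layer absorbs almost every incoming wave, and this argument fails. However, the layer acts only through the value $y(r_0)$. The absorption is therefore switched off at a Kelvin wave whose pressure vanishes at $r_0$. These resonances are too narrow to locate by an asymptotic expansion. We instead factor $D$ exactly for real $\sigma$:

$$
D=y^\infty(r_0)\,(\mathfrak m\,y_0-\chi_0).
$$

The real vector $(y_0,\chi_0)$ describes the core, and the complex number $\mathfrak m$ describes the layer and its exterior. The sign of $\operatorname{Im}\mathfrak m$ records whether radiation or absorption prevails, and it changes with the phase $kS$. Along a curve of constant phase in the $(k,\sigma)$ plane, $(y_0,\chi_0)$ turns many times. These two facts force a zero of $D$ that survives a shift of $\sigma$ into the upper half-plane.

### 2.4. Organization

Section 3 justifies the outer approximation. Sections 4 and 5 construct $X^\infty$ and $X^0$. Section 6 treats the critical layer. In Section 7 we solve the dispersion relation and prove Theorem 1.1. Section 8 proves Theorems 1.2 and 1.3. Two lemmas on ordinary differential equations are in the Appendix.

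## 3. The mixed type system in the ring

Let $(k,\sigma)\in\mathbb H$, and let $\sigma_0\in[\varepsilon^2,4\varepsilon^2]$ be real with $|\sigma-\sigma_0|\le1/k$. Define

$$
\Omega(r_c)=\sigma_0,\qquad \ell_c=\Big(\frac N{k|\Omega'(r_c)|}\Big)^{1/2},\qquad d=\varepsilon^4 .
$$

The functions $Z$ and $\Omega-r^{-2}$ decay rapidly with all their derivatives. Hence

$$
r_c=\sigma_0^{-1/2}+O(\varepsilon^\infty),\qquad |\Omega'(r_c)|\sim\varepsilon^3,\qquad \ell_c\prec k^{-1/2}. \tag{3.1}
$$

Fix $R>r_*$ such that $\Omega(R)<N$ and $|\Phi|\le\Omega^2/4$ on $[R,\infty)$.

### 3.1. The inner edge

**Case A.** Whenever $r_0$ is involved, we take $\sigma=\sigma_0$ real and set $\zeta=0$. Define $r_0$ by $\Omega(r_0)=N+\sigma_0$. As $\varepsilon\to0$, $r_0$ tends to the point $r_N\in(r_*,R)$ where $\Omega=N$. Fix $r_a\in(r_*,r_N)$. Since $\Phi<\Omega^2$ on $(r_*,\infty)$, we have on $[r_a,R]$

$$
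P\sim1,\qquad Q=\frac{q_0}{r-r_0}+O(1),\qquad q_0=\frac{Nr_0}{2|\Omega'(r_0)|}. \tag{3.2}
$$

Set $\ell_0=(k^2q_0P(r_0))^{-1}$ and $u_T=2T^{1/2}$.

**Case B.** Turning points may be degenerate, so we select $\sigma_0$.

**Lemma 3.1.** *There are $\sigma_0\in[2\varepsilon^2,3\varepsilon^2]$ and $r_0\in[r_*+c\varepsilon^2,R-c]$ such that $G=(\Omega-\sigma_0)^2-\Phi$ satisfies*

$$
G(r_0)=0,\qquad G'(r_0)>\varepsilon^3,\qquad G\ge\varepsilon^7/2\ \text{ on }[r_0+d,R].
$$

*Proof.* Cover $[r_*,R]$ by $O(\varepsilon^{-3})$ intervals of length $\varepsilon^3$. Suppose that one of them contains a point with $|G|\le\varepsilon^6$ and $|G'|\le\varepsilon^3$. Then $|G|\le C\varepsilon^6$ at its midpoint. Since $\partial_{\sigma_0}G\le-c$, this confines $\sigma_0$ to a set of measure $O(\varepsilon^6)$. The union of these sets has measure $O(\varepsilon^3)$. So some $\sigma_0\in[2\varepsilon^2,3\varepsilon^2]$ satisfies

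$$
|G|>\varepsilon^6\quad\text{or}\quad|G'|>\varepsilon^3\qquad\text{at every point of }[r_*,R]. \tag{3.3}
$$

We have $G(r_*)\le-c\varepsilon^2$ and $G(R)\ge c$. Let $r_0$ be the largest zero of $G$ in $[r_*,R]$. It lies in the stated interval, and $G'(r_0)>\varepsilon^3$. The minimum of $G$ on $[r_0+d,R]$ is attained at an endpoint or at a critical point. Taylor's formula and (3.3) give the last bound. ∎

In Case B we fix this $\sigma_0$. At $\sigma=\sigma_0$ we have $|\omega|\le N-\sigma_0$ on $[r_*,\infty)$, so $N^2-\omega^2\ge c\varepsilon^2$ there. Let $P_0'$ and $Q_0$ be the values of $P'$ and $Q$ at $(r_0,\sigma_0)$. Then $c\varepsilon^3\le P_0'\le C$ and $c\le Q_0\le C\varepsilon^{-2}$. For $|r-r_0|\le d$,

$$
P=P_0'(r-r_0)(1+O(\varepsilon))+O(1/k),\qquad Q=Q_0(1+O(\varepsilon)). \tag{3.4}
$$

Set $\ell_0=(k^2P_0'Q_0)^{-1/3}$ and $u_T=\frac23T^{3/2}$. Note that $(kP_0'\ell_0)^{-1}\prec k^{-1/3}$. Define

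$$
\tau=-\int_{r_0}^{r_c-d}\partial_\sigma\mu(r,\sigma_0)\,dr, \tag{3.5}
$$

and write

$$
\sigma=\sigma_0+\frac\zeta{k\tau},\qquad |\zeta|\le1,\quad\operatorname{Im}\zeta\ge0. \tag{3.6}
$$

We show below that $c/\varepsilon\le\tau\prec1$. In particular $|\sigma-\sigma_0|\le1/k$.

### 3.2. Outer approximation

In both cases put

$$
S=S(\sigma_0)=\int_{r_0}^{r_c}\big(\mu^2(r,\sigma_0)\big)_+^{1/2}dr,\qquad r_1=r_0+T\ell_0,
$$

$$
I_1=[r_1,\,r_c-T\ell_c],\qquad I_2=[r_c+T\ell_c,\infty).
$$

Let $\mathrm{Err}(I)$ be the error functional of Lemma A.1 for the system (2.4).

**Proposition 3.2.** *We have $\mathrm{Err}(I_1)+\mathrm{Err}(I_2)\le CT^{-1/2}+o(1)$, and $\operatorname{Im}\kappa\ge0$ on $I_2$. Moreover,*

$$
\int_{I_1}|\operatorname{Im}\kappa|\,dr\le2,\qquad \int_{I_1}\kappa\,dr=kS-u_T-\frac{T^2}2-\zeta+o(1). \tag{3.7}
$$

*The assertions about $I_2$ hold on all of $\mathbb H$, with $\sigma_0=\operatorname{Re}\sigma$.*

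*Proof.* **Away from $r_0$ and $r_c$.** On $[R,r_c/2]$ we have $\Omega\ge(4-o(1))\sigma_0$. At $\sigma=\sigma_0$ this gives $\omega^2\ge\Omega^2/2$, and hence $\frac12\le rP\le\frac32$. For $r\ge r_c/2$ and $|r-r_c|\ge\ell_c$ we have $|\omega|\ge1/k$. There $rP-1$ and its derivatives in $r$ and $\sigma$ are $O(\varepsilon^\infty)$, and they decay rapidly in $r$.

Combine this with (3.2) or Lemma 3.1. On $I_1\cup I_2$, the functions $P$ and $Q$ are positive at $\sigma_0$, and they change by factors $1+o(1)$ when $\sigma_0$ is replaced by $\sigma$. At distance at least $d$ from $r_0$ and $r_c$, the quantities $|\omega|$, $|N^2-\omega^2|$ and $r|P|$ exceed $\varepsilon^C$. There

$$
|\mu|^{-1}\prec1,\qquad |\gamma|+|\mu'|\prec r^{-1},\qquad |\gamma'|\prec r^{-2},
$$

so the terms of $\mathrm{Err}$ containing $\gamma$ contribute $\prec k^{-1}$. On all of $I_1\cup I_2$ we have $|F|\prec(kr^2|\omega|)^{-1}$, so $\int|F|\prec k^{-1}\log k$.

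**Near $r_0$ and $r_c$.** Let $\bar r$ be one of these points, $\ell$ its length scale, and $x=(r-\bar r)/\ell$. By (3.1), (3.2) and (3.4), on the part of $I_1\cup I_2$ with $|r-\bar r|\le d$,

$$
\kappa=\ell^{-1}|x|^{n/2}(1+o(1)),\qquad |\gamma|+\Big|\frac{\kappa'}\kappa\Big|\le\frac C{|r-\bar r|},\qquad |\gamma'|\le\frac C{|r-\bar r|^2}.
$$

Here $n=2$ at $r_c$, while at $r_0$ we have $n=-1$ in Case A and $n=1$ in Case B. In Case B we have used $|Q'/Q|\le C\varepsilon^{-2}$, $|Q''/Q|\le C\varepsilon^{-4}$ and $|P''/P|\le C\varepsilon^{-3}/|r-r_0|$. These regions therefore contribute at most $CT^{-1-n/2}\le CT^{-1/2}$.

**The phase.** The identity $\mu^2=-1+(N^2-\Phi)/(N^2-\omega^2)$ gives $\operatorname{Im}\mu\ge0$ on $I_2$, where $\operatorname{Re}\omega>0$. The two end intervals of $[r_0,r_c]\setminus I_1$ contribute $u_T+o(1)$ and $T^2/2+o(1)$ to $kS$. This proves (3.7) for $\zeta=0$.

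In Case B we have, in the ring,

$$
-\partial_\sigma\mu=\frac{N^2-\Phi}{(rP)^{1/2}(N^2-\omega^2)^{3/2}} .
$$

At $\sigma_0$ this is positive, since $\Phi<\omega^2<N^2$. It is $\prec1+|r-r_0|^{-1/2}$, and it equals $(1+o(1))/N$ for $r_c/2\le r\le r_c-\ell_c$. Hence $c/\varepsilon\le\tau\prec1$ and $-\int_{I_1}\partial_\sigma\mu\,dr=\tau+o(1)$.

For $|\sigma-\sigma_0|\le1/k$ we also have $|\partial_\sigma^2\mu|\prec1+|r-r_0|^{-3/2}$ on $I_1$. So the second-order Taylor remainder of $\kappa$ in $\sigma$ has $L^1(I_1)$ norm $\prec k^{-1}\ell_0^{-1/2}\prec k^{-2/3}$. Now (3.7) follows from (3.6). ∎

## 4. The radiating solution

Here we carry the outgoing wave across the corotation radius and through the ring.

**Proposition 4.1.** *There is a nonzero solution $X^\infty$ that decays exponentially when $\operatorname{Im}\sigma>0$ and whose value at $r=R$ is continuous on $\mathbb H$. For the parameters of Section 3.1 and large $T$, we have $w_+^\infty(r_1)\ne0$ and*

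$$
\rho^\infty(r_1)=-\frac i{\sqrt2}\,e^{2i(kS-\zeta-u_T)}+O(T^{-1/2})+o(1). \tag{4.1}
$$

*Proof.* **Step 1. Construction.** Let $X^\infty$ be the solution given by Lemma A.1(2) on $[2/\varepsilon,\infty)$. It is continuous in $(k,\sigma)$. If $\operatorname{Im}\sigma>0$, then $\operatorname{Im}\kappa$ has a positive limit as $r\to\infty$, which gives the decay. The same lemma on $I_2$ gives

$$
\rho^\infty(r_c+T\ell_c)=O(T^{-1/2})+o(1). \tag{4.2}
$$

To cross $r_c$ we use (2.2) in the form

$$
\eta'=\Big(\frac1{kr}-kQ\Big)\varphi-h\omega Z\eta,\qquad
\varphi'=\frac kr\eta-\frac{kZ'}\omega\eta+hZ(\omega\varphi+kZ\eta).
$$

Apply Lemma A.2 on $[1/(4\varepsilon),2/\varepsilon]$ with $(f_1,f_2)=(\eta,\varphi)$, $a=\omega$ and $s=kZ'/\Omega'$. It continues $X^\infty$ across $r_c$, continuously up to $\operatorname{Im}\sigma=0$.

**Step 2. Inner approximation.** Put

$$
x=\frac{r-r_c}{\ell_c},\qquad Y=\varphi-s\eta\log\omega,\qquad V=\frac{k\ell_c}{r_c}\eta .
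$$

For $|x|\le T$ we have $\omega=|\Omega'(r_c)|\ell_c(x+o(1))$. The functions $Z$, $s$ and $s'$ are $O(\varepsilon^\infty)$ there. So the coefficients of the system for $(Y,V)$ converge in $L^1(-T,T)$ to those of

$$
Y_x=V,\qquad V_x=-x^2Y. \tag{4.3}
$$

At $x=\pm T$, up to a common factor and an error $o(1)(|Y|+|V|)$, we have $w_\pm=|x|^{1/2}Y\mp i|x|^{-1/2}V$.

**Step 3. Connection formula.** We use the following facts from [14, §10.4, §10.17]:

$$
H^{(1)}_\alpha=\frac{J_{-\alpha}-e^{-i\pi\alpha}J_\alpha}{i\sin\pi\alpha},\qquad
H_\alpha^{(1,2)}(u)=\Big(\frac2{\pi u}\Big)^{1/2}e^{\pm i(u-\alpha\pi/2-\pi/4)}\big(1+O(u^{-1})\big). \tag{4.4}
$$

The expansion holds as $u\to+\infty$ and may be differentiated.

Let $u=x^2/2$. The functions $x^{1/2}J_{-1/4}(u)$ and $x^{1/2}J_{1/4}(u)$ extend to an even and an odd solution of (4.3). Hence the solution equal to $x^{1/2}H^{(1)}_{1/4}(u)$ for $x>0$ equals

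$$
-i\sqrt2\,|x|^{1/2}\Big(2^{-1/2}H^{(1)}_{1/4}(u)+e^{-i\pi/4}H^{(2)}_{1/4}(u)\Big)\qquad\text{for }x<0.
$$

For $x<0$, to leading order, $H^{(1)}$ contributes to $w_-$ and $H^{(2)}$ to $w_+$. This solution therefore has $\rho=O(T^{-2})$ at $x=T$, and $\rho=-i2^{-1/2}e^{iT^2}+O(T^{-2})$ at $x=-T$. By (4.4), the transfer matrix of (4.3) from $T$ to $-T$, in the variables $w_\pm$, is bounded uniformly in $T$. So (4.2) yields

$$
\rho^\infty(r_c-T\ell_c)=-\frac i{\sqrt2}e^{iT^2}+O(T^{-1/2})+o(1).
$$

By Lemma A.1(1), passing to $r_1$ multiplies $\rho^\infty$ by $\exp(2i\int_{I_1}\kappa)$, up to an error of the same size. With (3.7), this gives (4.1). ∎

## 5. The regular solution

This section constructs $X^0$. We then count its oscillations in Case A and compute its reflection coefficient in Case B.

### 5.1. Construction near the axis

Assume $\operatorname{Im}\sigma>0$ or $N<N_*$. Then $k_0=k|N^2-\omega(0)^2|^{-1/2}$ is finite, and $k_0\ge ck$.

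**Lemma 5.1.** *There are a constant $\delta_0\in(0,1)$ and a solution $X^0$, continuous in $(k,\sigma)$, such that $|\psi|+|\varphi|\le Cr$ and $|p|\sim r$ for $r\le\delta_0/k_0$. For real $\sigma$, this solution is real and $y^0>0$ on that interval.*

*Proof.* For $r\le1/k_0$ we have $|\omega(r)^2-\omega(0)^2|\le Cr^2\le Ck^{-2}|N^2-\omega(0)^2|$. Hence $|h|\le Ck_0^2r$. Also $Z'=O(r)$. Thus (2.2) reads

$$
(\psi,\varphi)'=-r^{-1}(\varphi,\psi)+\mathsf B(r)(\psi,\varphi),\qquad |\mathsf B(r)|\le Ck_0^2r .
$$

Let $\Pi_\pm$ be the orthogonal projections onto $(1,\pm1)$. Put $(\psi,\varphi)=rv$, where

$$
v(r)=(1,-1)+\int_0^r\Big(\Pi_-+\frac{s^2}{r^2}\Pi_+\Big)\mathsf B(s)v(s)\,ds .
$$

Iteration gives $v=(1,-1)+O(k_0^2r^2)$. Since $\omega(0)+Z(0)=\sigma+\Omega(0)$, we get $p=-r\big(\Omega(0)+O(k_0^2r^2)+o(1)\big)$. The claims follow for small $\delta_0$. ∎

### 5.2. Counting Kelvin waves in Case A

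For real $\sigma$ and $r\le r_a$, define the Prüfer angle $\vartheta$ by requiring $(r^{1/2}y^0,r^{-1/2}\eta^0)$ to be a positive multiple of $(\sin\vartheta,\cos\vartheta)$. We normalize it by $0<\vartheta<\pi$ for $r\le\delta_0/k_0$. It is continuous in $(r,k,\sigma)$.

**Proposition 5.2.** *In Case A,*

$$
\vartheta(r_a)=-kS_{\rm in}(\sigma)+O(k^{2/3}),\qquad S_{\rm in}(\sigma)=\int_0^{r_a}\Big(\frac{(\Phi-\omega^2)_+}{\omega^2-N^2}\Big)^{1/2}dr .
$$

*The function $S_{\rm in}$ is nondecreasing for small $\sigma\ge0$, and $S_{\rm in}(0)>0$.*

*Proof.* On $[0,r_a]$ the functions $P_1=rP$ and $Q_1=Q/r$ are bounded in $C^1$, and $Q_1\le-c$. Also $k_0\sim k$. For $r\ge\delta_0/k_0$, (2.3) gives

$$
\vartheta'=k(P_1\cos^2\vartheta+Q_1\sin^2\vartheta)+O(1/r).
$$

Hence $\vartheta(k^{-1/3})=O(k^{2/3})$.

Divide $[k^{-1/3},r_a]$ into intervals of length $l\sim k^{-2/3}$. On each of them, $\vartheta$ lies between the solutions with the same initial value of

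$$
\vartheta'=k(A\cos^2\vartheta+B\sin^2\vartheta),\qquad (A,B)=(P_1\pm Cl,\ Q_1\pm Cl),
$$

where $P_1$ and $Q_1$ are frozen at the left endpoint. Here $B<0$. If $A<0$, such a solution decreases by $\pi$ over each length $\pi/(k\sqrt{AB})$. If $A\ge0$, it is trapped between equilibria. In both cases its increment is $-kl(AB)_+^{1/2}+O(1)$.

The function $x\mapsto x_+^{1/2}$ is $\frac12$-Hölder. Summing therefore gives the formula, with error $O(kl^{1/2}+1/l)=O(k^{2/3})$. Finally, $\omega^2$ decreases as $\sigma$ increases, and $\Phi>\Omega^2$ near the axis. ∎

### 5.3. Reflection at the turning point in Case B

**Proposition 5.3.** *In Case B, uniformly for $|\zeta|\le1$ with $\operatorname{Im}\zeta\ge1/20$, we have $w_+^0(r_1)\neq0$ and*

$$
\rho^0(r_1)=-ie^{-2iu_T}+O(T^{-3/2})+o(1). \tag{5.1}
$$

The region $r<r_0$ may contain other turning points and a critical layer. The following inequality is all that we need from it.

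**Lemma 5.4.** *If $\operatorname{Im}\sigma>0$ and $r_*\le r\le R$, then $k\operatorname{Im}\sigma\int_{r_*}^r|X^0|^2\le C|X^0(r)|^2$.*

*Proof.* Put $\xi=k\eta/\omega$. By (2.3),

$$
p'=\frac{2\Omega}{r\omega}p+\frac{\omega^2-\Phi}r\xi,\qquad
\xi'=-\frac{2\Omega}{r\omega}\xi+\Big(\frac1{r\omega^2}+\frac{k^2r}{\omega^2-N^2}\Big)p .
$$

Let $H=\operatorname{Im}(\xi\bar p)$ and $\varpi=-\operatorname{Re}\omega$. Then $H(0)=0$, $\varpi\sim1$ on $[0,R]$, and

$$
H'=\frac{2\operatorname{Im}\sigma}r\Big(\varpi\Big|\xi+\frac{\Omega p}{\varpi|\omega|^2}\Big|^2+\Gamma|p|^2\Big),\qquad
\Gamma=\frac{\varpi k^2r^2}{|N^2-\omega^2|^2}-\frac{\Omega^2-\varpi^2}{\varpi|\omega|^4}.
$$

On $[0,R]$ we have $\Gamma\ge ck^2r^2/|N^2-\omega^2|-C\varepsilon^2$. For $r\le\delta_0/k_0$ this gives $\Gamma\ge ck_0^2r^2-C\varepsilon^2$. By Lemma 5.1,

$$
\int_0^{\delta_0/k_0}\Gamma|p|^2\frac{dr}r\ge k_0^{-2}(c\delta_0^4-C\varepsilon^2\delta_0^2)>0 .
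$$

For $r\ge\delta_0/k_0$ we have $|N^2-\omega^2|\le k^2/k_0^2+Cr^2\le Ck^2r^2/\delta_0^2$, so $\Gamma>0$. Therefore $H(r_*)\ge0$.

On $[r_*,R]$ we have $\Gamma\ge ck^2$, and hence $H'\ge ck^2\operatorname{Im}\sigma\,|X^0|^2$. Since $H\le Ck|X^0|^2$, the lemma follows. ∎

*Proof of Proposition 5.3.* **Step 1. Growth through the evanescent zone.** Let $J=-\operatorname{Re}(\eta^0\bar y^0)$. By (2.3),

$$
J'=\Big(k\operatorname{Re}Q-\frac1{kr}\Big)|y^0|^2-k\operatorname{Re}P\,|\eta^0|^2+O(|\operatorname{Im}\beta|)|y^0||\eta^0| .
$$

Here $\operatorname{Im}\beta=O(1/k)$. By (3.4), $J$ increases on $[r_0-d,r_0-\ell_0]$, and

$$
J'\ge ck\varepsilon^7|X^0|^2\ge ck\varepsilon^7|J|\qquad\text{on }[r_0-d,\,r_0-d/4]. \tag{5.2}
$$

Suppose that $J(r_0-d/4)\le0$. Then $J\le0$ on this whole interval. For $r\in[r_0-d,r_0-3d/4]$, (5.2) gives

$$
ck\varepsilon^7\int_{r_0-d/2}^{r_0-d/4}|X^0|^2\le-J(r_0-d/2)\le e^{-ck\varepsilon^{11}}|X^0(r)|^2 .
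$$

So some $r_2\in[r_0-d/2,r_0-d/4]$ satisfies $|X^0(r)|^2\ge e^{\sqrt k}|X^0(r_2)|^2$ for all these $r$. Lemma 5.4 at $r_2$ then gives $k\operatorname{Im}\sigma\,d\,e^{\sqrt k}\le C$. This is false, because $k\operatorname{Im}\sigma\ge1/(20\tau)$ and $\tau\prec1$. Hence $J>0$ on $[r_0-d/4,r_0-\ell_0]$.

**Step 2. Inner approximation.** Put $x=(r-r_0)/\ell_0$, $Y=\eta^0$ and $V=-k\ell_0Q_0y^0$. Normalize by $|Y(0)|^2+|V(0)|^2=1$. By (3.4), the system for $(Y,V)$ converges locally uniformly to $Y_x=V$, $V_x=-xY$.

By Step 1, every subsequential limit satisfies $(|Y|^2)_x=2\operatorname{Re}(Y\bar V)\ge0$ for $x\le-1$. It is thus bounded as $x\to-\infty$, so it is a nonzero multiple of $\mathrm{Ai}(-x)$. At $x=T$,

$$
\rho^0=\frac{V-iT^{1/2}Y}{V+iT^{1/2}Y}+o(1).
$$

By [14, §9.7],

$$
\mathrm{Ai}(-T)=\frac{\cos(u_T-\frac\pi4)+O(T^{-3/2})}{\pi^{1/2}T^{1/4}},\qquad
\mathrm{Ai}'(-T)=\frac{\sin(u_T-\frac\pi4)+O(T^{-3/2})}{\pi^{1/2}T^{-1/4}} .
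$$

Substituting gives (5.1). ∎

## 6. The critical layer

Throughout this section we are in Case A. On $[r_a,R]$, apply Lemma A.2 to (2.3) with

$$
(f_1,f_2)=(y,\eta),\qquad a=\omega+N,\qquad s=\frac{kr\omega^2}{(N-\omega)\Omega'} .
$$

It continues $X^0$ and $X^\infty$ across the layer. It also shows that $D$, evaluated at $r_a$, is continuous on all of $\mathbb H$. For real $\sigma$, the functions $y$ and $\chi=\eta-sy\log a$ are continuous at $r_0$, and $s(r_0)=-kq_0$.

**Proposition 6.1.** *Let $(k,\sigma)\in\mathbb H$ with $\sigma$ real. Then $y^\infty(r_0)\ne0$ and*

$$
W:=\frac{D}{y^\infty(r_0)}=\mathfrak m\,y_0-\chi_0, \tag{6.1}
$$

*where $(y_0,\chi_0)\in\mathbb R^2\setminus\{0\}$ and $\mathfrak m\in\mathbb C$ are continuous in $(k,\sigma)$. Moreover:*

1. *We have*
$$
\frac{\operatorname{Im}\mathfrak m}{\pi kq_0}=\frac1{3-2\sqrt2\cos(2kS(\sigma))}-1+o(1). \tag{6.2}
$$
2. *There is a continuous function $\Theta(k,\sigma)$ such that $(y_0,-\operatorname{Re}W)$ is a positive multiple of $(\sin\Theta,\cos\Theta)$, and*
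$$
\Theta=-kS_{\rm in}(\sigma)+O(k^{2/3}). \tag{6.3}
$$

*Proof.* **Step 1. Inner approximation of $X^\infty$.** Put $x=(r-r_0)/\ell_0$, $Y=y^\infty$ and $V=\eta^\infty/(kq_0)$. In this step we normalize by $|Y(T)|^2+|V(T)|^2=1$. By (3.2), on $(0,T]$ the system is

$$
Y_x=V,\qquad V_x=-Y/x, \tag{6.4}
$$

up to coefficients that are uniformly $o(1)$. In the variables $(Y,V+Y\log x)$, the coefficients converge in $L^1(0,T)$. Hence $Y(0)=Y_*(0)+o(1)$, where $Y_*$ solves (6.4) with the same data at $x=T$. Write

$$
Y_*=\sqrt x\,\big(AH_1^{(1)}(2\sqrt x)+BH_1^{(2)}(2\sqrt x)\big).
$$

We have $uH_1^{(1,2)}(u)\to\mp2i/\pi$ as $u\to0$ [14, §10.7]. The flux $\operatorname{Im}(Y_*'\bar Y_*)$ is constant, and (4.4) evaluates it at infinity. This gives

$$
Y_*(0)=-\frac i\pi(A-B),\qquad \operatorname{Im}(Y_*'\bar Y_*)=\frac{|A|^2-|B|^2}\pi .
$$

At $x=T$, the amplitudes $w_\pm$ are proportional to $Y\mp iT^{1/2}V+o(1)$. By (4.4), they are therefore proportional to $Ae^{i(u_T-3\pi/4)}$ and $Be^{-i(u_T-3\pi/4)}$, up to errors $(O(T^{-1/2})+o(1))(|A|+|B|)$. Comparing with (4.1), we find

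$$
\frac BA=\frac{e^{2ikS}}{\sqrt2}+O(T^{-1/2})+o(1).
$$

In particular $y^\infty(r_0)\ne0$. The flux $\operatorname{Im}(\eta^\infty\bar y^\infty)$ is constant on $(r_0,r_c)$, since (2.3) is real there. We obtain

$$
\frac{\operatorname{Im}(\eta^\infty\bar y^\infty)}{\pi kq_0|y^\infty(r_0)|^2}=\frac{1-|B/A|^2}{|1-B/A|^2}+o(1)=\frac1{3-2\sqrt2\cos2kS}+O(T^{-1/2})+o(1). \tag{6.5}
$$

The left side does not depend on $T$, so the total error is $o(1)$.

**Step 2. The logarithmic jump.** For $r<r_0$, the solution $X^0$ is real and $\log a=\log|a|+i\pi$. Put

$$
y_0=y^0(r_0),\qquad \chi_0=\lim_{r\uparrow r_0}\big(\eta^0-sy^0\log|a|\big).
$$

Both numbers are real, and $\chi^0(r_0)=\chi_0+i\pi kq_0y_0$. They are not both zero, by uniqueness in Lemma A.2. The change of variables $(y,\eta)\mapsto(y,\chi)$ has determinant one, so $D=y^0\chi^\infty-\chi^0y^\infty$ at $r_0$. This is (6.1), with

$$
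\mathfrak m=\frac{\chi^\infty(r_0)}{y^\infty(r_0)}-i\pi kq_0 .
$$

For $r>r_0$ the logarithm is real, so $\operatorname{Im}(\chi^\infty\bar y^\infty)=\operatorname{Im}(\eta^\infty\bar y^\infty)$ there. Now (6.2) follows from (6.5).

**Step 3. The angle.** On $[r_a,r_0)$ we have $P>0>Q$, and hence

$$
(y^0\eta^0)'=kP(\eta^0)^2+\Big(\frac1{kr}-kQ\Big)(y^0)^2>0 .
$$

So $y^0$ vanishes at most once there. Join the vector $(r^{1/2}y^0,r^{-1/2}\eta^0)|_{r=r_a}$ to $(y_0,-\operatorname{Re}W)$ by the following path:

- rescale the two coordinates by positive factors, to reach $(y^0,\eta^0)$ at $r_a$;
- shear the second coordinate, to reach $(y^0,\eta^0-sy^0\log|a|)$ at $r_a$;
- move $r$ from $r_a$ to $r_0$, to reach $(y_0,\chi_0)$;
- shear again, to reach $(y_0,\chi_0-y_0\operatorname{Re}\mathfrak m)$.

This path avoids the origin and depends continuously on $(k,\sigma)$. Continuing the angle $\vartheta(r_a)$ along it defines $\Theta$. The first coordinate changes sign at most once, so $|\Theta-\vartheta(r_a)|\le2\pi$. Proposition 5.2 gives (6.3). ∎

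## 7. The dispersion relation

We first check that the phase in the ring and the phase in the core can be varied independently.

**Lemma 7.1.** *In Case A, $S(\sigma)$ is continuous and has a limit $S(0)\in(0,\infty)$ as $\sigma\downarrow0$. Moreover, $S(\varepsilon^2)-S(4\varepsilon^2)\ge\varepsilon/(3N)$ for small $\varepsilon$.*

*Proof.* On $[r_0,R]$, $\mu$ is $(r-r_0)^{-1/2}$ times a smooth positive function of $(r,\sigma)$. The substitution $r=r_0+(R-r_0)v^2$ shows that $\int_{r_0}^R\mu\,dr$ is smooth in $\sigma$ near $0$.

On $[R,r_c]$, the function $(\mu^2)_+^{1/2}$ is at most $C\Omega$ and is nonincreasing in $\sigma$. Dominated convergence gives the first assertion. By monotonicity and (3.1),

$$
S(\varepsilon^2)-S(4\varepsilon^2)\ge\frac1N\int_{1/(2\varepsilon)}^{1/\varepsilon}(r^{-2}-\varepsilon^2)\,dr-C\varepsilon^2=\frac\varepsilon{2N}-C\varepsilon^2 .\qquad∎
$$

### 7.1. Proof of Theorem 1.1 for $N<N_*$

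We use the Poincaré–Miranda theorem [13]. Let $F_1,F_2$ be continuous real functions on a rectangle. Suppose that $F_1$ is positive on one side and negative on the opposite side, and that $F_2$ has the same property on the other two sides. Then $F_1$ and $F_2$ have a common zero.

Let $n=\lfloor2\varepsilon^{-M}S(0)/\pi\rfloor$. On the rectangle $\mathcal R=[0,\pi/2]\times[\varepsilon^2,4\varepsilon^2]$ define

$$
k(\alpha,\sigma)=\frac{n\pi+\alpha}{S(\sigma)} .
$$

For small $\varepsilon$, all the pairs $(k(\alpha,\sigma),\sigma)$ belong to $\mathbb H$. Since $3-2\sqrt2<1<3+2\sqrt2$, formula (6.2) gives

$$
\operatorname{Im}\mathfrak m>0\ \text{ on }\{\alpha=0\},\qquad \operatorname{Im}\mathfrak m<0\ \text{ on }\{\alpha=\pi/2\}. \tag{7.1}
$$

By Lemma 7.1, every value of $k$ on the side $\sigma=4\varepsilon^2$ exceeds every value on the side $\sigma=\varepsilon^2$ by at least $c\varepsilon^{1-M}$. The function $S_{\rm in}$ is nondecreasing and at least $S_{\rm in}(0)>0$. So (6.3) gives

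$$
\min_{\sigma=\varepsilon^2}\Theta-\max_{\sigma=4\varepsilon^2}\Theta\ge c\varepsilon^{1-M}-C\varepsilon^{-2M/3}.
$$

The right side tends to infinity because $M>3$. Hence there is $\Theta_*\in\frac\pi2+\pi\mathbb Z$ with

$$
\Theta>\Theta_*\ \text{ on }\{\sigma=\varepsilon^2\},\qquad \Theta<\Theta_*\ \text{ on }\{\sigma=4\varepsilon^2\}. \tag{7.2}
$$

Now fix $\varepsilon$. For $0<\delta\le\varepsilon^M/3$, define on $\mathcal R$

$$
W_\delta=\frac{D(k,\sigma+i\delta)}{y^\infty(r_0)} .
$$

The denominator, like $y_0$ and $\mathfrak m$, is still evaluated at the real frequency $\sigma$. Since $D$ is continuous on $\mathbb H$, we have $W_\delta\to W$ uniformly as $\delta\to0$. For small $\delta$, the vector $(y_0,-\operatorname{Re}W_\delta)$ therefore does not vanish, and it has a continuous angle $\Theta_\delta$ that converges uniformly to $\Theta$. Set

$$
F_1=\Theta_\delta-\Theta_*,\qquad F_2=y_0\operatorname{Im}W_\delta+(\operatorname{Re}W_\delta)^2\operatorname{Im}\mathfrak m .
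$$

By (6.1), $\operatorname{Im}W=y_0\operatorname{Im}\mathfrak m$. So $F_2$ converges uniformly to $\big(y_0^2+(\operatorname{Re}W)^2\big)\operatorname{Im}\mathfrak m$, which has the sign of $\operatorname{Im}\mathfrak m$.

By (7.1) and (7.2), there is $\delta_\varepsilon>0$ such that the Poincaré–Miranda theorem applies for all $\delta\in(0,\delta_\varepsilon)$. Consider a common zero of $F_1$ and $F_2$. From $F_1=0$ we get $\cos\Theta_\delta=0$, that is, $\operatorname{Re}W_\delta=0$ and $y_0\ne0$. Then $F_2=0$ gives $\operatorname{Im}W_\delta=0$. Thus $D(k,\sigma+i\delta)=0$, and $(k,\sigma+i\delta)$ is an unstable mode with growth rate $\delta$. ∎

### 7.2. Proof of Theorem 1.1 for $N\ge N_*$

Take $\sigma_0$ from Lemma 3.1. Since $S(\sigma_0)\ge\int_R^{R+1}\mu\,dr\ge c$, we can choose $k\in[\varepsilon^{-M},3\varepsilon^{-M}]$ with $kS\in\pi\mathbb Z$. Let $\zeta_*=\frac i4\log2$, and fix $0<\varrho\le1/10$.

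On the disc $|\zeta-\zeta_*|\le\varrho$, Propositions 4.1 and 5.3 show that $\rho^0(r_1)$ and $\rho^\infty(r_1)$ are continuous in $\zeta$. They also give

$$
ie^{2iu_T}\big(\rho^0(r_1)-\rho^\infty(r_1)\big)=1-e^{-2i(\zeta-\zeta_*)}+O(T^{-1/2})+o(1).
$$

Choose $T$ large and then $\varepsilon$ small. The left side then has winding number one along the boundary circle, so it vanishes inside the disc. At that point $X^0$ and $X^\infty$ are proportional, and $\sigma=\sigma_0+\zeta/(k\tau)$ has positive imaginary part. Since $\varrho$ is arbitrary, we obtain $\operatorname{Im}\sigma=(\log2+o(1))/(4k\tau)$. ∎

## 8. Nonlinear instability

We follow Grenier's method of high-order approximate solutions [7]. See [1] for the passage from linear to nonlinear instability for columns in a homogeneous fluid.

### 8.1. The linearized operator

For $j\in\mathbb Z$, let $\mathcal X_j$ be the space of $f=(u,b)\in L^2$ with $\operatorname{div}u=0$ whose cylindrical components are functions of $r$ times $e^{ij(\theta+kz)}$. We use the norm $(\|u\|_{L^2}^2+N^{-2}\|b\|_{L^2}^2)^{1/2}$. With $\mathbb P$ the Leray projector, the inviscid linearized operator on $\mathcal X_j$ is the bounded operator

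$$
Lf=-\Big(\mathbb P\big[ij\Omega u+2\Omega e_z\times u-be_z+r\Omega'u_re_\theta\big],\ \ ij\Omega b+N^2u_z\Big).
$$

**Lemma 8.1.** *Let $j\in\mathbb Z$ and $\operatorname{Re}\lambda>0$.*

1. *If $\lambda$ is in the spectrum of $L$ on $\mathcal X_j$, then it is an eigenvalue and a pole of the resolvent. Moreover, $j\ne0$ and $\operatorname{Re}\lambda\le\sup|r\Omega'|$.*
2. *If $f\in\mathcal X_j$ and $(\lambda-L)f\in H^\infty$, then $f\in H^\infty$.*
3. *Let $g(t)$ be a polynomial with coefficients in $\mathcal X_j\cap H^\infty$. Then $(\partial_t-L)f=e^{\lambda t}g(t)$ has a solution $e^{\lambda t}\tilde g(t)$, with $\tilde g$ a polynomial of the same kind. If $g$ is constant and $\lambda$ is not an eigenvalue, $\tilde g$ can be taken constant.*

*Proof.* (1) Without the term $r\Omega'u_re_\theta$, the operator is skew-adjoint. This term has norm at most $\sup|r\Omega'|$. It is compact, because the divergence condition bounds $u_r$ in $H^1_{\rm loc}(0,\infty)$ and $r\Omega'$ vanishes at $0$ and at infinity. For $j=0$ it is absent, since $ru_r$ is then constant and hence zero. The analytic Fredholm theorem gives the claim.

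(2) For $j=0$ we have $Lf=(be_z,-N^2u_z)$, and the claim is immediate. Let $j\ne0$ and $g=(\lambda-L)f$. Then

$$
\mathsf Kf+(\nabla p,0)=g,\qquad p=\frac{\partial_zp}{ijk}\in H^1,
$$

where the matrix field $\mathsf K$ is bounded with all its Cartesian derivatives.

For $r>0$, the azimuthal, vertical and buoyancy equations express $u_\theta,u_z,b$ through $u_r,p,g$, because $\lambda+ij\Omega\notin\{0,\pm iN\}$. The radial equation and the divergence condition then form a linear differential system for $(u_r,p)$ with smooth coefficients. So $f$ is smooth for $r>0$.

Near the axis and near infinity, $r\Omega'$ is small and $\mathsf K$ is uniformly invertible. There, substituting $f=\mathsf K^{-1}(g-(\nabla p,0))$ in $\operatorname{div}u=0$ gives a second-order equation for $p$ in the horizontal variables. Its principal part is a small perturbation of a nonzero constant times the Laplacian. Interior elliptic estimates, summed over unit discs near infinity, give $p\in H^\infty$ and $f\in H^\infty$.

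(3) For $g=t^lg_0/l!$, take

$$
f(t)=\operatorname{Res}_{\lambda'=\lambda}\ e^{\lambda't}(\lambda'-\lambda)^{-l-1}(\lambda'-L)^{-1}g_0 .
$$

It has the required form by (1). Its coefficients belong to $H^\infty$ by (2), applied successively from the top degree down. ∎

### 8.2. Proof of Theorems 1.2 and 1.3

**Step 1. The growing mode.** An unstable mode gives an eigenfunction of $L$ in $\mathcal X_1$ with eigenvalue $-i\sigma$. Indeed, it is bounded and $p\in H^1$, so the equations hold across the axis in the sense of distributions.

Let $\Lambda$ be the supremum of the real parts of the eigenvalues of $L$ on all the spaces $\mathcal X_j$. Then $0<\Lambda<\infty$ by Lemma 8.1. Choose an eigenvalue $\lambda$ with $\lambda_r=\operatorname{Re}\lambda>\Lambda/2$, and an eigenfunction $f_*=(u_*,b_*)\in\mathcal X_{j_0}$. We have $j_0\ne0$ and $f_*\in H^\infty$. The buoyancy equation shows that $u_*\ne0$.

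**Step 2. The approximate solution.** Put

$$
\mathcal B(f,\tilde f)=-\big(\mathbb P(u\cdot\nabla\tilde u),\,u\cdot\nabla\tilde b\big),\qquad \mathsf Df=\big(\Delta u,\mathrm{Pr}^{-1}\Delta b\big),\qquad \mathsf V=(U^\nu-U,0).
$$

The perturbation $f=(u-U^\nu,b)$ must solve

$$
\partial_tf=Lf+\nu\mathsf Df+\mathcal B(\mathsf V,f)+\mathcal B(f,\mathsf V)+\mathcal B(f,f). \tag{8.1}
$$

Since $\Delta U=\nabla^\perp Z\in H^\infty$, the field $\mathsf V$ has a Taylor expansion in $\nu t$ to any order in every Sobolev space. Its coefficients lie in $\mathcal X_0\cap H^\infty$. We set

$$
f^{\rm app}=\sum_{n=1}^{n_0}\sum_{l=0}^{l_0}\delta^n\nu^lf_{n,l}(t),\qquad f_{1,0}=\operatorname{Re}(e^{\lambda t}f_*),\qquad l_0\ge 2n_0/\varkappa,
$$

and match the powers $\delta^n\nu^l$ in (8.1). This expresses $(\partial_t-L)f_{n,l}$ through terms of lower order. The form $\mathcal B$ maps smooth elements of $\mathcal X_j\times\mathcal X_{j'}$ into $\mathcal X_{j+j'}$.

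By induction and Lemma 8.1(3), each $f_{n,l}$ can be chosen real and equal to a finite sum of terms $e^{\lambda't}g(t)$. Here $\operatorname{Re}\lambda'=n\lambda_r$, and $g$ is a polynomial with coefficients in some $\mathcal X_j\cap H^\infty$. For $l=0$ these polynomials are constant, since $n\lambda_r>\Lambda$ for $n\ge2$.

Let $A(t)=\delta e^{\lambda_rt}$. Define $T_\delta$ by $A(T_\delta)=A_0$, with $A_0\le1$ to be chosen. For $t\le T_\delta$, $l\ge1$ and small $\delta$, we have $\nu^l(1+t)^C\le\delta^{\varkappa l/2}$. Let $\mathsf R$ be the residual of $f^{\rm app}$ in (8.1). It contains only terms with $n>n_0$ or $l>l_0$, and the Taylor remainder of $\mathsf V$. Hence

$$
\|f^{\rm app}-\delta f_{1,0}\|_{H^{m+1}}\le C(A^2+\delta^{\varkappa/2}A),\qquad \|\mathsf R\|_{H^m}\le CA^{n_0+1}. \tag{8.2}
$$

**Step 3. The exact solution.** Let $f$ solve (8.1) with $f(0)=f^{\rm app}(0)$. By the standard energy method [10, Chapter 3], it exists in $H^m$ as long as its $H^m$ norm stays bounded.

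Put $g=f-f^{\rm app}$. The diffusion terms have a good sign, and all derivatives of $U^\nu$ are bounded uniformly in $\nu$ and $t$. While $\|f^{\rm app}\|_{H^{m+1}}\le1$ and $\|g\|_{H^m}\le1$, the usual commutator estimate gives

$$
\frac d{dt}\|g\|_{H^m}\le C_m\|g\|_{H^m}+\|\mathsf R\|_{H^m},
$$

with $C_m$ independent of $n_0$, $l_0$, $\nu$ and $\delta$.

Choose $n_0$ with $n_0\lambda_r>C_m$. By (8.2) and Gronwall's inequality, $\|g\|_{H^m}\le CA^{n_0+1}$. If $A_0$ is small, the two bounds assumed above therefore persist up to $T_\delta$.

Since $j_0\ne0$, the velocity part of $\delta f_{1,0}(T_\delta)$ has zero vertical mean, and its $L^2$ norm is $A_0\|u_*\|_{L^2}/\sqrt2$. Thus

$$
\|u_{\ne}(T_\delta)\|_{L^2}\ge cA_0-C(A_0^2+\delta^{\varkappa/2}A_0)\ge cA_0/2,
$$

once $A_0$ and then $\delta$ are small. Also $\|f(0)\|_{H^m}\le C\delta$ and $T_\delta\le C|\log\delta|$. This proves Theorem 1.2.

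**Step 4. The Lamb–Oseen vortex.** Its vorticity at $t=0$ is $Z=2e^{-r^2}$, which satisfies (1.2). Letting $\varepsilon\to0$ in Theorem 1.1 gives infinitely many unstable modes. Fix one of them, and apply Theorem 1.2 with $\delta=\nu^{n+1}$ and $\varkappa=1/(n+1)$. This proves Theorem 1.3. ∎

## Appendix. Two lemmas on ordinary differential equations

The first lemma is a form of the classical Liouville–Green approximation.

**Lemma A.1.** *Consider $w_\pm'=\pm i\kappa w_\pm+\gamma w_\mp+(Fw)_\pm$ on an interval $I$, with $\kappa,\gamma\in C^1$ and $\kappa\ne0$. Assume that*

$$
\mathrm{Err}(I):=\sup_I\Big|\frac\gamma\kappa\Big|+\int_I\Big(\Big|\Big(\frac\gamma\kappa\Big)'\Big|+\frac{|\gamma|^2}{|\kappa|}+|F|\Big)dr\le1 .
$$

1. *If $I$ is compact and $\int_I|\operatorname{Im}\kappa|\le2$, the transfer matrix across $I$ is $\operatorname{diag}(e^{i\int_I\kappa},e^{-i\int_I\kappa})+O(\mathrm{Err}(I))$. The corresponding statement holds for its inverse.*
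2. *If $I=[a,\infty)$ and $\operatorname{Im}\kappa\ge0$, there is a solution $w(r)=e^{i\int_a^r\kappa}\big((1,0)+O(\mathrm{Err}([r,\infty)))\big)$. Changing $a$ multiplies this solution by a constant.*

*Proof.* Let $\mathsf S=\begin{pmatrix}0&-i\\ i&0\end{pmatrix}$ and $g=-\gamma/(2\kappa)$. The substitution $w=(1+g\mathsf S)\tilde w$ cancels the term $\gamma w_\mp$. It gives

$$
\tilde w'=i\kappa\operatorname{diag}(1,-1)\tilde w+\tilde F\tilde w,\qquad |\tilde F|\le C(|g'|+|g\gamma|+|F|).
$$

Part (1) follows from Gronwall's inequality. For part (2), put $\tilde w=e^{i\int_a^r\kappa}v$ and solve

$$
v(r)=(1,0)-\int_r^\infty\operatorname{diag}\big(1,e^{2i\int_r^{r'}\kappa}\big)\tilde F(r')v(r')\,dr'
$$

by iteration. This is possible because the exponential has modulus at most one. ∎

The iteration also shows that the solution in (2) is continuous in parameters, provided that $\kappa$ and $g$ are continuous in them locally uniformly and $\tilde F$ is continuous in $L^1$. This is the case in Section 4.

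**Lemma A.2.** *Let $I$ be a compact interval on which $\Omega'<0$. Let $a=\omega-\omega_*$ with $\omega_*\in\mathbb R$ and $\operatorname{Im}\sigma\ge0$, and let $\mathsf L=\log a$ with $\arg a\in[0,\pi]$. Consider*

$$
f_1'=A_{11}f_1+A_{12}f_2,\qquad f_2'=\Big(A_{21}+s\frac{a'}a\Big)f_1+A_{22}f_2,
$$

*where $A_{ij}$, $s$ and $s'$ are continuous in $(r,k,\sigma)$. Then $f_1$ and $g=f_2-s\mathsf Lf_1$ solve*

$$
\begin{aligned}
f_1'&=(A_{11}+s\mathsf LA_{12})f_1+A_{12}g,\\
g'&=\big(A_{21}+(sA_{22}-sA_{11}-s')\mathsf L-s^2A_{12}\mathsf L^2\big)f_1+(A_{22}-s\mathsf LA_{12})g .
\end{aligned}
$$

*The Cauchy problem for this system has a unique solution, which is continuous in $(r,k,\sigma)$ and in the data up to $\operatorname{Im}\sigma=0$. For real $\sigma$, this defines the continuation of solutions across the zero of $a$.*

*Proof.* The system follows by differentiation. Taking $\Omega(r)$ as the variable of integration shows that $\sigma\mapsto\mathsf L$ is continuous from the closed upper half-plane into $L^2(I)$. So the coefficients depend continuously on $(k,\sigma)$ in $L^1(I)$. Picard iteration and Gronwall's inequality finish the proof. ∎
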